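\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\gh}{\mathfrak h}
\newcommand{\gt}{\mathfrak t}
\newcommand{\on}{\operatorname}
\newcommand{\CH}{\on{CH}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\RHOM}{\mathrm R\mathcal{H}om}
\newcommand{\ch}{\on{ch}}
\newcommand{\td}{\on{td}}
\newcommand{\id}{\on{id}}
\newcommand{\sgn}{\on{sgn}}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\wt}{\widetilde}

\newtheorem{Lm}{Lemma}
\newtheorem{Pp}{Proposition}
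\newtheorem{Th}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem*{MTh}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\newcommand{\para}[1]{\par\medskip\noindent #1\ }

\begin{document}
\title{Kimura's conjecture for EPW surfaces\\ and moduli spaces in Enriques categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove Kimura's finite-dimensionality conjecture for the surface of bitangents of any smooth quartic surface without lines, for all smooth EPW surfaces, and for a series of varieties of unbounded dimension attached to Gushel--Mukai threefolds. For the surfaces we determine the Chow motive and deduce Voisin's conjecture on zero-cycles. The proofs rest on a formula for the diagonal of a moduli space of objects in a category whose Serre functor is an involution composed with the shift by 2.
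\end{abstract}

\section*{Introduction}

0.1. A Chow motive is \emph{finite-dimensional} if it is a direct sum $N^+\oplus N^-$ with $\wedge^kN^+=0$ and $\on{Sym}^kN^-=0$ for large $k$. S.~Kimura \cite{Ki} and P.~O'Sullivan conjectured that the motive of every smooth projective variety has this property. In this paper we prove the conjecture for some varieties attached to Fano threefolds.

The conjecture is open already for surfaces. It holds for varieties dominated by products of curves \cite{Ki} and for threefolds with representable $\CH_0$ \cite{GG}. For surfaces with $p_g=0$ it is equivalent to Bloch's conjecture, a proof of which has been announced in \cite{OA}. For surfaces with $p_g>0$ it is known in special families, such as Fano surfaces of cubic threefolds \cite{Di} and certain K3 surfaces of large Picard number (see \cite{FF} for recent results).

Moduli spaces are another source of examples. Let $M$ be a fine projective moduli space of stable sheaves on a curve or surface $X$, and suppose that $\Ext^2(E,E')=0$ for all $E,E'$ in $M$. G.~Ellingsrud and S.~A.~Str{\o}mme \cite{ES} and A.~Beauville \cite{Be} showed that \emph{the diagonal of $M$ is a Chern class of the complex on $M\times M$ with fibres $\RHom(E,E')[1]$}. E.~Markman \cite{Ma} proved the same formula for K3 and abelian surfaces. Such a formula places the motive of $M$ in the tensor category generated by that of $X$, as shown by S.~del Ba\~no \cite{dB} for curves and by T.-H.~B\"ulles \cite{Bu} for K3 and abelian surfaces.

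\para{0.2.} Our simplest example is classical. Let $Q\subset\PP^3$ be a smooth complex quartic surface containing no line. Its bitangent lines form a smooth surface $Y$ of general type with
\begin{equation}\label{inv}
q(Y)=0,\qquad p_g(Y)=45,\qquad b_2(Y)=190,\qquad K_Y^2=360.
\end{equation}
It has an \'etale double cover $\wt Y$ whose Albanese variety $J$ has dimension 10 (G.~Welters \cite{We}). These surfaces deform to the \emph{EPW surfaces}, the singular loci of Eisenbud--Popescu--Walter sextics, which depend on 20 parameters (cf.\ Sect.~2.4 and \cite{Fe,CVZ}).

We show that \emph{for every such surface of bitangents and every smooth EPW surface there is an isomorphism of Chow motives
$$
\gh(Y)\cong\one\oplus\gh^2(J)\oplus\LL^2 .
$$}
In particular, $\gh(Y)$ is finite-dimensional. As far as we know, this was open for both families. As a consequence, $Y$ satisfies the conjecture of C.~Voisin \cite{Vo1} on zero-cycles on self-products.

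\para{0.3.} The surface $\wt Y$ is a moduli space of objects in the Kuznetsov component $\cA\subset\Db(X)$ of a Fano threefold $X$. The threefold is the double cover of $\PP^3$ branched along $Q$ in the first case, and a Gushel--Mukai threefold in the second. The Serre functor of $\cA$ has the form $\tau[2]$ with $\tau^2\cong\id$, as for an Enriques surface.

A.~Perry, L.~Pertusi and X.~Zhao \cite{PPZ} studied moduli spaces in such \emph{Enriques categories}. For a very general Gushel--Mukai threefold and coprime integers $a,b$ they obtain a smooth projective moduli space $M$ of dimension $m=a^2+b^2+1$, on which $\tau$ acts freely. The quotient $M/\tau$ is a Lagrangian subvariety of a hyperk\"ahler variety, fixed by an antisymplectic involution. For $m=2$ it is an EPW surface.

The results of 0.1 do not apply to $M$. Indeed, $\Hom(E,E')$ jumps along the diagonal $\Delta\subset M\times M$, whereas $\Ext^2(E,E')$ jumps along the graph $\Gamma$ of $\tau$.

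\para{0.4.} Let $W$ be the complex on $M\times M$ with fibres $\RHom(E,E')$. The Main Theorem (Sect.~4.1) states that \emph{
$$
c_m(-W)=[\Delta]+(-1)^m[\Gamma],
$$
so the part of $\gh(M)$ on which $\tau$ acts by $(-1)^m$ lies in the tensor category generated by $\gh(X)$.}

For even $m$ this part is the motive of $M/\tau$. We thus obtain Kimura's conjecture for the varieties $M/\tau$ of 0.3 in dimensions $2,6,14,18,26,\ldots$ We also show that they are connected, have no odd cohomology, and have no holomorphic $p$-forms for $p>10$ (Theorem~\ref{Th_Fano}).

The method does not reach the other eigenspace of $\tau$. In particular, we do not prove that $\gh(\wt Y)$ is finite-dimensional, nor that $\gh(M/\tau)$ is when $m$ is odd.

\para{0.5.} Sect.~1 collects the facts on motives that we need. Sect.~2 fixes the hypotheses on $M$ and checks them in the examples. In Sect.~3 we describe $W$ locally and compute the action of $\tau$ on tautological classes. The Main Theorem and its applications are proved in Sect.~4. A computation of Chern classes is left to the appendix.

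All varieties are defined over $\CC$. Chow groups, cohomology and motives have rational coefficients.

\section{Chow motives}

1.1\ \ We write $\gh(Y)$ for the contravariant Chow motive of a smooth projective variety $Y$, and put $\LL=\one(-1)$. For a motive $N$ let $\langle N\rangle$ be the smallest full subcategory that contains $N$ and all $\one(n)$ and is closed under direct sums, tensor products and direct summands. We use the following results.

\begin{itemize}
\item[(M1)] Motives of abelian varieties are finite-dimensional. If $N$ is finite-dimensional, so is every object of $\langle N\rangle$ \cite{Ki}.
\item[(M2)] An endomorphism of a finite-dimensional motive that acts by zero on cohomology is nilpotent \cite{Ki}.
\item[(M3)] If $X$ is a smooth Fano threefold with intermediate Jacobian $J(X)$, then $\gh(X)\in\langle\gh^1(J(X))\rangle$ \cite{GG}. The cycle map is injective on $\CH^i(X)$ for $i\ne2$, and the Abel--Jacobi map identifies its kernel on $\CH^2(X)$ with $J(X)(\CC)\otimes\QQ$ \cite{BS}.
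\item[(M4)] The motive of an abelian variety $J$ of dimension $g\ge2$ is a sum $\oplus_i\gh^i(J)$ with $\gh^i(J)^\vee=\gh^{2g-i}(J)(g)$. A symmetric ample class $\theta$ gives an isomorphism $\theta^{g-2}:\gh^2(J)\to\gh^{2g-2}(J)(g-2)$ \cite{Kn}.
\end{itemize}

By (M2), a finite-dimensional motive with zero cohomology is zero. By (M2) and the Cayley--Hamilton theorem, an endomorphism of a finite-dimensional motive is invertible as soon as it is invertible on cohomology.

\para{1.2} Let $M$ and $X$ be smooth and projective, with $M$ of pure dimension $m\ge1$. For $B\in\CH^*(M\times X)$ let $R(B)\subset H^*(M)$ be the subalgebra generated by the \emph{K\"unneth components} of $B$. These are the classes $p_{M*}(B_j\cdot p_X^*\alpha)$, where $B_j$ is the part of $B$ of codimension $j$ and $\alpha\in H^*(X)$ is homogeneous. The next lemma is the argument of \cite{Bu}.

\begin{Lm}\label{Lm_factor}
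Let $A,B\in\CH^*(M\times X)$, and let $\gamma_k$ be the part of codimension $k$ of
$$
\gamma=p_{12*}(p_{13}^*A\cdot p_{23}^*B)\in\CH^*(M\times M),
$$
where the $p_{ij}$ are the projections of $M\times M\times X$. Let $e\in\CH^m(M\times M)$ be an idempotent correspondence which is a polynomial in $\gamma_1,\ldots,\gamma_m$ for the intersection product. Then $(M,e)\in\langle\gh(X)\rangle$ and $e_*H^*(M)\subset R(B)$.
\end{Lm}

\begin{proof}
By base change and the projection formula, a monomial $\gamma_{k_1}\cdots\gamma_{k_r}$ is a sum of compositions $\beta\circ\alpha$ of correspondences through $X^r$, where
$$
\alpha=\prod_{s=1}^r q_s^*A_{i_s},\qquad \beta=\prod_{s=1}^r q_s^*B_{j_s},
$$
and $q_s:M\times X^r\to M\times X$ is the $s$-th projection. The image of $\beta_*:H^*(X^r)\to H^*(M)$ lies in $R(B)$, which gives the second assertion. Summing over the monomials, we write $e=g\circ f$ with $f:\gh(M)\to N$ and $g:N\to\gh(M)$, where $N$ is a finite sum of motives $\gh(X^r)(n)$. Then $(eg)\circ(fe)=e$, so $(M,e)$ is a direct summand of $N$.
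\end{proof}

\noindent 1.3\ \ The next two lemmas are needed only for surfaces. The first is a standard specialization argument.

\begin{Lm}\label{Lm_spec}
Let $\cY\to T$ be a smooth projective family over a smooth irreducible variety, whose fibres have no odd cohomology. Suppose that the set of $t\in T$ with $\gh(\cY_t)$ finite-dimensional is not contained in a countable union of proper closed subsets. Then $\gh(\cY_t)$ is finite-dimensional for all $t$.
\end{Lm}

\begin{proof}
Put $k=1+\dim H^*(\cY_t)$. The motive $\wedge^k\gh(\cY_t)$ has zero cohomology, so it vanishes if and only if $\gh(\cY_t)$ is finite-dimensional. Its vanishing means that the alternating sum of the graphs of the permutations of $\cY_t^k$ is zero in $\CH^*(\cY_t^{2k})$. This sum is the restriction of a cycle on the $2k$-fold fibre power of $\cY$ over $T$. The set of $t$ where such a restriction vanishes is a countable union of closed subsets (\cite{Vo2}, Lemma~3.2). By assumption, one of them is $T$.
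\end{proof}

\begin{Lm}\label{Lm_surf}
Let $Y$ be a connected smooth projective surface with $q(Y)=0$ and finite-dimensional motive. Let $J$ be an abelian variety of dimension $g\ge2$ with $b_2(J)=b_2(Y)$. Suppose that some morphism $\gh(J)\to\gh(Y)$ induces a bijection $H^{2,0}(J)\to H^{2,0}(Y)$. Then $\gh(Y)\cong\one\oplus\gh^2(J)\oplus\LL^2$.
\end{Lm}

\begin{proof}
Write $\rho$ for the Picard number. Splitting off the orthogonal complement of a point, the fundamental class and a basis of divisor classes gives
$$
\gh(Y)=\one\oplus\LL^{\oplus\rho(Y)}\oplus\gt(Y)\oplus\LL^2,\qquad \gt(Y)^\vee\cong\gt(Y)(2)
$$
(cf.\ \cite{KMP}). By (M4), the pairing $(x,y)\mapsto xy\theta^{g-2}$ on $\gh^2(J)$ is perfect. It is nondegenerate on the N\'eron--Severi group by the Hodge index theorem. Hence in the same way
$$
\gh^2(J)=\LL^{\oplus\rho(J)}\oplus\gt(J),\qquad\gt(J)^\vee\cong\gt(J)(2).
$$
In both cases the cohomology of $\gt$ is the smallest rational Hodge substructure of $H^2$ whose complexification contains $H^{2,0}$, and it contains no nonzero Hodge class.

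So the induced morphism $f:\gt(J)\to\gt(Y)$ is bijective on cohomology. The same holds for its transpose $f':\gt(Y)\to\gt(J)$. By 1.1, both $ff'$ and $f'f$ are invertible, and $f$ is an isomorphism. Finally, $b_2(J)=b_2(Y)$ gives $\rho(J)=\rho(Y)$.
\end{proof}

\section{Enriques families}

2.1\ \ Let $X$ be a smooth projective variety and $\cA\subset\Db(X)$ an admissible subcategory. It has a Serre functor $S$. For $E,E'\in\cA$, composition followed by a trace map is a perfect pairing
\begin{equation}\label{serre}
\Hom(E',SE)\times\Hom(E,E')\to\Hom(E,SE)\to\CC .
\end{equation}

\begin{Def}\label{Def_fam}
An \emph{Enriques family} of dimension $m\ge1$ in $\cA$ is a triple $(M,\cE,\tau)$. Here $M$ is a nonempty smooth projective scheme of pure dimension $m$, $\tau$ is an involution of $M$ without fixed points, and $\cE$ is a perfect complex on $M\times X$ whose derived fibres $E_x$, $x\in M(\CC)$, lie in $\cA$. We require that
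\begin{itemize}
\item[i)] $\Ext^i(E_x,E_y)=0$ for $i<0$, and $\Hom(E_x,E_y)$ is $\CC$ for $x=y$ and $0$ otherwise;
\item[ii)] $SE_x\cong E_{\tau x}[2]$;
\item[iii)] the Kodaira--Spencer map $T_xM\to\Ext^1(E_x,E_x)$ is bijective;
\item[iv)] the class $v=\ch(E_x)\in H^*(X)$ does not depend on $x$.
\end{itemize}
\end{Def}

Let $\Delta$ be the diagonal of $M\times M$ and $\Gamma$ the graph of $\tau$. They are disjoint. By ii) and (\ref{serre}), $\Ext^i(E_x,E_y)$ is dual to $\Ext^{2-i}(E_y,E_{\tau x})$. So it vanishes for $i\notin\{0,1,2\}$, and $\Ext^2(E_x,E_y)\ne0$ exactly when $y=\tau x$. By iii) and iv), $\chi(E_x,E_y)=1-m$. Therefore
\begin{equation}\label{dims}
\big(\dim\Ext^i(E_x,E_y)\big)_{i=0,1,2}=
\begin{cases}
(1,\,m,\,0), & \text{if } (x,y)\in\Delta,\\
(0,\,m,\,1), & \text{if } (x,y)\in\Gamma,\\
(0,\,m-1,\,0), & \text{otherwise.}
\end{cases}
\end{equation}

\para{2.2} \emph{Quartic double solids}

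\smallskip\noindent
Let $X\to\PP^3$ be the double cover branched along a smooth quartic $Q$, and let $\iota$ be the covering involution. We have $\omega_X=\cO(-2)$ and $h^{2,1}(X)=10$. The Kuznetsov component is
$$
\cA=\{E\in\Db(X)\mid\RHom(\cO,E)=\RHom(\cO(1),E)=0\}.
$$
Its Serre functor is $\iota^*[2]$ \cite{Ku2}. Its numerical Grothendieck group has rank 2, and the Euler form on it is symmetric and negative definite \cite{Ku1}.

A \emph{line} on $X$ is a curve of degree 1 for $\cO(1)$. Let $M$ be the Hilbert scheme of lines, which is projective, and let $\cE$ be the ideal sheaf of the universal line.

\begin{Lm}\label{Lm_lines}
If $Q$ contains no line, then $(M,\cE,\iota)$ is an Enriques family of dimension $2$.
\end{Lm}

\begin{proof}
Let $I_l$ be the ideal sheaf of a line $l$. The sequence $0\to I_l\to\cO\to\cO_l\to0$ shows that $I_l\in\cA$. A line maps isomorphically onto a line of $\PP^3$, so it is $\iota$-stable only if that line lies in $Q$. Hence $\iota$ has no fixed point on $M$.

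Any morphism $I_l\to\cO$ is a scalar multiple of the inclusion, because $l$ has codimension 2. This gives i). Conditions ii) and iv) are clear. The Kodaira--Spencer map is the connecting homomorphism $\Hom(I_l,\cO_l)\to\Ext^1(I_l,I_l)$. It is injective, since $\Hom(I_l,I_l)\to\Hom(I_l,\cO)$ is bijective. Further,
$$
\chi(I_l,I_l)=\chi(\cO)-\chi(\cO_l)+\chi(\cO_l(-2))=-1,
$$
and $\Ext^i(I_l,I_l)=0$ for $i\ge2$ by i) and ii). So $\dim\Ext^1(I_l,I_l)=2$. As $M$ has dimension at least $\chi(N_{l/X})=2$ at $l$, it is a smooth surface, and iii) holds.
\end{proof}

The quotient $Y=M/\iota$ is the surface of bitangents of $Q$. By \cite{We}, the surface $\wt Y=M$ is connected with $q(\wt Y)=10$, and $Y$ has the invariants (\ref{inv}).

\para{2.3} \emph{Gushel--Mukai threefolds}

\smallskip\noindent
Let $X$ be a smooth intersection of $\on{Gr}(2,5)\subset\PP^9$ with a $\PP^7$ and a quadric. This is a Fano threefold with $h^{2,1}(X)=10$. If $\mathcal U$ is the tautological bundle of rank 2, the Kuznetsov component is
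$$
\cA=\{E\in\Db(X)\mid\RHom(\cO,E)=\RHom(\mathcal U^\vee,E)=0\}.
$$
We use the following results.
\begin{itemize}
\item[(G1)] We have $S\cong\tau[2]$ for an autoequivalence $\tau$ of $\cA$ with $\tau^2\cong\id$ \cite{KP}. The numerical Grothendieck group of $\cA$ is $\ZZ^2$, and in a suitable basis the Euler form is $\chi((a,b),(a',b'))=-aa'-bb'$ \cite{Ku1,KP}.
\item[(G2)] The category $\cA$ has a stability condition $\sigma$ \cite{BLMS} which is preserved by $\tau$ \cite{PR}.
\item[(G3)] If $X$ is very general and $a,b$ are coprime, the moduli space $M_{a,b}$ of $\sigma$-stable objects of class $(a,b)$ and of a fixed phase is nonempty, smooth and projective, of dimension $a^2+b^2+1$ \cite{PPZ}.
\end{itemize}

\begin{Lm}\label{Lm_GM}
In the situation of {\rm(G3)}, $M_{a,b}$ carries a universal object $\cE$, and $(M_{a,b},\cE,\tau)$ is an Enriques family.
\end{Lm}

\begin{proof}
Since $a$ and $b$ are coprime, there is $G\in\cA$ with $\chi(G,E)=1$ for $E$ in $M_{a,b}$. The line $\det\RHom(G,E)$ has weight 1 for the scalar automorphisms of $E$. It therefore trivializes the $\mathbb G_m$-gerbe of stable objects over $M_{a,b}$, and $\cE$ exists (cf.\ \cite{HL}, Sect.~4.6).

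The functor $\tau$ acts trivially on $\ZZ^2$, because the Euler form is symmetric and nondegenerate. By (G2) it induces an involution of $M_{a,b}$, for which ii) holds. Condition i) holds for stable objects of equal phase, while iii) and iv) hold because $M_{a,b}$ is a fine moduli space. By (G3), $\dim\Ext^1(E_x,E_x)=1-\chi(E_x,E_x)$. Hence $\Ext^2(E_x,E_x)=0$, that is, $\tau x\ne x$.
\end{proof}

\noindent 2.4\ \ \emph{EPW surfaces}

\smallskip\noindent
Let $V$ be a vector space of dimension 6, and let $A\subset\wedge^3V$ be a subspace which is Lagrangian for the wedge product. Put
$$
Y_A^{\ge k}=\{[u]\in\PP(V)\mid\dim(A\cap(u\wedge{\textstyle\bigwedge^2}V))\ge k\}.
$$
Let $T$ be the dense open subset of the Lagrangian Grassmannian where $A$ contains no nonzero decomposable vector and $Y_A^{\ge3}$ is empty. For $A\in T$ the locus $Y_A=Y_A^{\ge2}$ is a smooth connected surface, the singular locus of the sextic $Y_A^{\ge1}$ \cite{OG}. We call it a \emph{smooth EPW surface}. These surfaces form a smooth projective family over $T$. The following facts are known.
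\begin{itemize}
\item[(E1)] The surface $Y_A$ has the invariants (\ref{inv}) \cite{Fe}. It has a canonical \'etale double cover $\wt Y_A$, which varies in a family locally on $T$ \cite{DK1}. This cover is connected, and $q(\wt Y_A)=10$ \cite{DK2}.
\item[(E2)] For a general Gushel--Mukai threefold $X$, the minimal model of the surface of conics on $X$, with its natural involution, is isomorphic to some $\wt Y_A$ with its covering involution. A general $A$ arises in this way \cite{Lo,IM,DK3}.
\item[(E3)] This minimal model is isomorphic to a moduli space $M_{a,b}$ with $a^2+b^2=1$, and its involution corresponds to $\tau$ \cite{JLLZ}.
\end{itemize}

\section{The complex $\RHom(E_x,E_y)$}

3.1\ \ Fix an Enriques family $(M,\cE,\tau)$ of dimension $m$, and set
$$
W=\mathrm Rp_{12*}\,\RHOM(p_{13}^*\cE,\,p_{23}^*\cE).
$$
This is a perfect complex on $M\times M$, and its derived fibre at $(x,y)$ is $\RHom(E_x,E_y)$. We need to know that the two jump loci in (\ref{dims}) are reduced. Analogous statements, with both loci equal to the diagonal, are proved in \cite{Ma} for sheaves on symplectic surfaces and in (\cite{Ly}, Sect.~3.3) for the universal deformation of a local system on a curve. As in \cite{Ly}, we work with a minimal model of the complex.

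\begin{Pp}\label{Pp_local}
Every point $z\in M\times M$ has a Zariski neighbourhood on which $W$ is quasi-isomorphic to one of the following complexes.
\begin{itemize}
\item[a)] If $z\notin\Delta\cup\Gamma$: the sheaf $\cO^{m-1}$ in degree $1$.
\item[b)] If $z\in\Delta$: a complex $\cO\to\cO^m$ in degrees $0,1$, whose entries generate the ideal of $\Delta$.
\item[c)] If $z\in\Gamma$: a complex $\cO^m\to\cO$ in degrees $1,2$, whose entries generate the ideal of $\Gamma$.
\end{itemize}
\end{Pp}

\begin{proof}
Write $z=(x,y)$. Near $z$, represent $W$ by a bounded complex $(K,d)$ of free modules of finite rank with $d(z)=0$. The fibre of $K^i$ at $z$ is $\Ext^i(E_x,E_y)$, so the ranks are given by (\ref{dims}). This proves a). In cases b) and c), (\ref{dims}) also shows that the $m$ entries of $d$ vanish simultaneously exactly on $\Delta$, resp.\ on $\Gamma$. It remains to show that their differentials at $z$ are linearly independent, for then their zero scheme is smooth near $z$, hence reduced.

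Let $u\in T_yM$. Restrict $\cE$ to the corresponding first order neighbourhood of $y$ and push forward to $X$. The resulting object $E_u$ fits in a triangle
$$
E_y\to E_u\to E_y\xrightarrow{\ \mathrm{ks}(u)\ }E_y[1],
$$
where $\mathrm{ks}$ is the Kodaira--Spencer map. Apply $\RHom(E_x,-)$. By base change, the result is the triangle obtained by restricting $K$ along the tangent vector $(0,u)$ and tensoring with $0\to\CC\to\CC[t]/(t^2)\to\CC\to0$. Comparing the connecting maps, we find that the derivative of $d$ along $(0,u)$ is, up to sign,
$$
\Ext^i(E_x,E_y)\to\Ext^{i+1}(E_x,E_y),\qquad f\mapsto\mathrm{ks}(u)\circ f .
$$

In case b) take $i=0$ and $f=\id$. The map $u\mapsto\mathrm{ks}(u)$ is bijective by Definition~\ref{Def_fam}, iii), as required. In case c) we must check, again using iii), that the composition pairing
$$
\Ext^1(E_y,E_y)\times\Ext^1(E_x,E_y)\to\Ext^2(E_x,E_y)\cong\CC
$$
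is perfect. Since $E_y[2]\cong SE_x$, this is the pairing (\ref{serre}) for $E=E_x$ and $E'=E_y[1]$.
\end{proof}

\noindent 3.2\ \ The local description determines one Chern class of $W$.

\begin{Lm}\label{Lm_Chern}
Let $Z$ be a smooth projective scheme, and let $Z_0,Z_2\subset Z$ be disjoint smooth closed subschemes of pure codimension $m\ge1$. Let $W$ be a perfect complex on $Z$ having the local forms of Proposition~\ref{Pp_local}, with $Z_0,Z_2$ in place of $\Delta,\Gamma$. Then
$$
c_m(-W)=[Z_0]+(-1)^m[Z_2]\quad\text{in }\CH^m(Z).
$$
\end{Lm}

We prove this in Appendix~\ref{App}. We will also use that
\begin{equation}\label{twist}
c_m(\xi\otimes L)=c_m(\xi)
\end{equation}
for a $K$-theory class $\xi$ of rank $m-1$ and a line bundle $L$. Indeed, for $i<m$ the coefficient of $c_i(\xi)c_1(L)^{m-i}$ on the left is $\binom{m-1-i}{m-i}=0$. This is a polynomial identity. So the expression of $c_m(\xi)$ in terms of $\ch(\xi)$ does not change when $\ch(\xi)$ is multiplied by $e^{\ell}$, for any rational divisor class $\ell$.

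\para{3.3} \emph{The action of $\tau$ on tautological classes}

\smallskip\noindent
In this subsection $X$ is a quartic double solid or a Gushel--Mukai threefold, $\cA$ is its Kuznetsov component, and $m\ge2$.

\begin{Pp}\label{Pp_sign}
There is $\ell\in\CH^1(M)$ such that, for $\kappa=\ch(\cE)\,e^{\ell/2}$, the involution $\tau^*$ acts by $(-1)^k$ on $R(\kappa)\cap H^k(M)$ for all $k$.
\end{Pp}

\begin{proof}
Let $G_1,G_2$ be the two exceptional bundles in the definition of $\cA$. The inclusion of $\cA$ has the left adjoint $\mathrm L_1\mathrm L_2$, where $\mathrm L_iF$ is the cone of $\RHom(G_i,F)\otimes G_i\to F$. Hence
$$
S^{-1}E[2]\cong\mathrm L_1\mathrm L_2(E\otimes\omega_X^{-1})[-1]\qquad\text{for }E\in\cA .
$$
The right hand side makes sense relative to $M$. Applied to $\cE$, it gives a perfect complex $\cE'$ on $M\times X$ with fibres $E_{\tau x}$. By Grothendieck--Riemann--Roch, $\ch(\cE')=(\id\otimes\Phi)\ch(\cE)$ in $H^*(M)\otimes H^*(X)$, where
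$$
\Phi(\alpha)=-\lambda_1\lambda_2(\alpha\, e^{-K_X}),\qquad
\lambda_i(\alpha)=\alpha-\chi(G_i,\alpha)\ch(G_i).
$$

The odd cohomology of $X$ is $H^3(X)$. On it, multiplication by $e^{-K_X}$ and the maps $\lambda_i$ are the identity, so $\Phi=-1$ there. Let $N\subset H^{\mathrm{even}}(X)$ be the subspace defined by $\chi(G_1,\alpha)=\chi(G_2,\alpha)=0$. It is spanned by the Chern characters of objects of $\cA$. The Euler form on $N$ is symmetric and nondegenerate, so $S$ acts trivially on $N$, and $\Phi=1$ there. Since $\mathrm Rp_{M*}\RHOM(G_i,\cE)=0$, the class $\ch(\cE)$ lies in $H^*(M)\otimes(N\oplus H^3(X))$. Its total degree is even. We conclude that $\ch(\cE')=\ch(\cE)^\sharp$, where $\sharp$ denotes multiplication by $(-1)^k$ on $H^k(M)\otimes H^*(X)$.

The fibres of $\mathrm Rp_{M*}\RHOM(\cE',(\tau\times\id)^*\cE)$ have no cohomology in negative degrees and one-dimensional cohomology in degree 0. As $M$ is reduced, the cohomology sheaf in degree 0 is a line bundle $\cL$ whose formation commutes with restriction to points. The evaluation map $\cE'\otimes\cL\to(\tau\times\id)^*\cE$ is then an isomorphism. With $\ell=c_1(\cL)$ we get
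$$
\tau^*\ch(\cE)=e^{\ell}\ch(\cE)^\sharp .
$$
Apply this twice and take the component in $H^2(M)\otimes H^*(X)$. It gives $(\ell+\tau^*\ell)\otimes v=0$. Now $v\ne0$, because $\chi(v,v)=1-m$. So $\tau^*\ell=-\ell$ in cohomology, and $\tau^*\kappa=\kappa^\sharp$. Thus $\tau^*$ has the stated sign on the generators of $R(\kappa)$.
\end{proof}

\section{Main Theorem}

4.1\ \ For an Enriques family $(M,\cE,\tau)$ and $\epsilon=\pm1$, the correspondence $\frac12([\Delta]+\epsilon[\Gamma])$ is idempotent. Let $\gh(M)^\epsilon$ be the motive that it defines. Its cohomology $H^*(M)^\epsilon$ is the $\epsilon$-eigenspace of $\tau^*$, and $\gh(M)^+\cong\gh(M/\tau)$.

\begin{MTh}
Let $(M,\cE,\tau)$ be an Enriques family of dimension $m$ in an admissible subcategory of $\Db(X)$, and put $\epsilon=(-1)^m$. Then
\begin{equation}\label{main}
[\Delta]+\epsilon[\Gamma]=c_m(-W)\quad\text{in }\CH^m(M\times M).
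\end{equation}
The motive $\gh(M)^\epsilon$ belongs to $\langle\gh(X)\rangle$. Besides, $H^*(M)^\epsilon\subset R(\ch(\cE)e^{\ell})$ for every $\ell\in\CH^1(M)$.
\end{MTh}

\begin{proof}
Formula (\ref{main}) follows from Proposition~\ref{Pp_local} and Lemma~\ref{Lm_Chern}. Take
$$
A=\ch(\cE^\vee)\,e^{-\ell}\td(X),\qquad B=\ch(\cE)\,e^{\ell}
$$
in Lemma~\ref{Lm_factor}. By Grothendieck--Riemann--Roch, $\gamma=\ch(W)\,e^{p_2^*\ell-p_1^*\ell}$. The class $-W$ has rank $m-1$, so by (\ref{twist}) the cycle $c_m(-W)$ is a polynomial in $\gamma_1,\ldots,\gamma_m$. Lemma~\ref{Lm_factor} now applies to the idempotent $\frac12c_m(-W)$.
\end{proof}

\noindent 4.2\ \ \emph{Fano threefolds}

\smallskip\noindent
By Lemma~\ref{Lm_GM}, the next theorem applies to all the spaces $M_{a,b}$ of a very general Gushel--Mukai threefold. The dimension of $M_{a,b}$ is even exactly when $a+b$ is odd.

\begin{Th}\label{Th_Fano}
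Let $X$ be a quartic double solid or a Gushel--Mukai threefold. Let $(M,\cE,\tau)$ be an Enriques family of dimension $m\ge2$ in its Kuznetsov component, and put $\epsilon=(-1)^m$. Then $\gh(M)^\epsilon$ lies in $\langle\gh^1(J(X))\rangle$, and $H^k(M)^\epsilon=0$ for $k\not\equiv m\bmod2$.

Assume that $m$ is even, and set $F=M/\tau$. Then
\begin{itemize}
\item[1)] the motive $\gh(F)$ is finite-dimensional;
\item[2)] $F$ is connected and has no cohomology in odd degrees;
\item[3)] for even $p$ the space $H^{p,0}(F)$ is a quotient of $\wedge^pH^{2,1}(X)$ and is spanned by products of holomorphic $1$-forms on $M$; in particular, $H^{p,0}(F)=0$ for $p>10$;
\item[4)] if $x,y\in M$ satisfy $c_2(E_x)=c_2(E_y)$ in $\CH^2(X)$, their images in $F$ have the same class in $\CH_0(F)$.
\end{itemize}
\end{Th}

\begin{proof}
The assertion on $\gh(M)^\epsilon$ follows from the Main Theorem and (M3). Together with (M1), it gives 1).

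Let $\kappa$ be as in Proposition~\ref{Pp_sign}. By the Main Theorem, $H^k(M)^\epsilon\subset R(\kappa)$. So $\tau^*$ acts on this space both by $(-1)^m$ and by $(-1)^k$, which proves the vanishing. By Definition~\ref{Def_fam}, iv), the part of $R(\kappa)$ of degree 0 is $\QQ\cdot1$. For even $m$ we get $H^0(F)=\QQ$, whence 2).

The even cohomology of $X$ is algebraic, so the generators of $R(\kappa)$ that come from it have Hodge type $(j,j)$. The generators obtained from $\kappa_j$ and $H^3(X)$ span a Hodge structure of types $(j-1,j-2)$ and $(j-2,j-1)$. For $p>0$, a class of type $(p,0)$ in $R(\kappa)\otimes\CC$ is therefore a polynomial in the classes of type $(1,0)$ obtained for $j=2$. These are the images of $H^{2,1}(X)$. This proves 3).

For 4) we argue as A.~Marian and X.~Zhao \cite{MZ} do for K3 surfaces. Restricting (\ref{main}) to $\{x\}\times M$ gives
$$
[x]+[\tau x]=c_m\big(-\mathrm Rp_{M*}\RHOM(p_X^*E_x,\cE)\big).
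$$
By Grothendieck--Riemann--Roch, the right hand side depends only on $\ch(E_x)\in\CH^*(X)$. By (M3), the latter is determined by $v$ and $c_2(E_x)$. It remains to push forward to $F$.
\end{proof}

\begin{Rem}
By 4) and (M3), all points in a fibre of the Abel--Jacobi map $M\to J(X)$ have the same class in $\CH_0(F)$. For $m>10$ these fibres have positive dimension. Note also that, by the first assertion of the theorem, the Hodge conjecture for the powers of $J(X)$ implies the Hodge conjecture for the powers of $F$.
\end{Rem}

\noindent 4.3\ \ \emph{Surfaces}

\begin{Th}\label{Th_surf}
Let $Y$ be the surface of bitangents of a smooth quartic surface without lines, or a smooth EPW surface. Let $J$ be the Albanese variety of its double cover $\wt Y$. Then
$$
\gh(Y)\cong\one\oplus\gh^2(J)\oplus\LL^2 .
$$
In particular, $\gh(Y)$ is finite-dimensional.
\end{Th}

\begin{proof}
Since $q(Y)=0$, the covering involution acts by $-1$ on $H^1(\wt Y)$. So the cup product gives a morphism of Hodge structures
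$$
\mu:H^2(J)=\wedge^2H^1(\wt Y)\to H^2(\wt Y)^+=H^2(Y).
$$
It is induced by a morphism of motives, namely pull-back along the Albanese map followed by one half of the push-forward to $Y$. We claim that
\begin{itemize}
\item[$(*)$] $\gh(Y)$ is finite-dimensional, and $\mu$ is surjective on the parts of type $(2,0)$.
\end{itemize}

\noindent\textbf{Step 1.} Suppose that $Y$ is a surface of bitangents, or the EPW surface attached to a very general Gushel--Mukai threefold. Then $\wt Y$ underlies an Enriques family of dimension 2 with $\wt Y/\tau=Y$. This is Lemma~\ref{Lm_lines} in the first case. In the second it follows from Lemma~\ref{Lm_GM}, (E2) and (E3). So $(*)$ holds by Theorem~\ref{Th_Fano}, 1) and 3).

\smallskip
\noindent\textbf{Step 2.} Consider the family of all $Y_A$, $A\in T$. By (E2), the $A$ covered by Step~1 do not lie in a countable union of proper closed subsets of $T$. Lemma~\ref{Lm_spec} shows that $\gh(Y_A)$ is finite-dimensional for every $A\in T$. By (E1), the cokernel of $\mu$ is, locally on $T$, a variation of Hodge structure. Its Hodge numbers are constant, as $T$ is connected. So its part of type $(2,0)$ vanishes for every $A$, which proves $(*)$ in all cases.

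\smallskip
\noindent\textbf{Step 3.} As $\dim J=10$, we have
$$
h^{2,0}(J)=\tbinom{10}{2}=45=p_g(Y),\qquad b_2(J)=\tbinom{20}{2}=190=b_2(Y).
$$
So $\mu$ is bijective on the parts of type $(2,0)$, and Lemma~\ref{Lm_surf} applies.
\end{proof}

Voisin \cite{Vo1} conjectured that, on any surface $Y$, the exterior product of more than $p_g(Y)$ zero-cycles from the Albanese kernel has zero antisymmetrization. C.~Vial \cite{Vi} proved the corresponding statement for abelian varieties: if $\dim J=g$, $k$ is even and $n>\binom gk$, then $\CH_0(\wedge^n\gh^{2g-k}(J))=0$.

\begin{Cor}
Let $Y$ be as in Theorem~\ref{Th_surf}, let $n\ge46$, and let $z_1,\ldots,z_n$ be zero-cycles of degree $0$ on $Y$. Then
$$
\sum_{s\in S_n}\sgn(s)\,z_{s(1)}\times\cdots\times z_{s(n)}=0\quad\text{in }\CH_0(Y^n).
$$
\end{Cor}

\begin{proof}
In the notation of Lemma~\ref{Lm_surf}, the $z_i$ lie in $\CH^2(\gt(Y))$. So the sum lies in $\CH^{2n}(\wedge^n\gt(Y))$. Since $\gt(Y)\cong\gt(J)$, this group is a direct summand of $\CH^{2n}(\wedge^n\gh^2(J))$. By (M4), the latter is $\CH_0(\wedge^n\gh^{18}(J))$, which vanishes by Vial's theorem.
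\end{proof}

\noindent 4.4\ \ \emph{Enriques surfaces}

\smallskip\noindent
The Main Theorem also applies when $X$ is an Enriques surface and $\cA=\Db(X)$.

\begin{Cor}
Let $M$ be a fine projective moduli space of stable sheaves with a fixed rational Chern character on an Enriques surface $X$. Assume that $E\otimes\omega_X\not\cong E$ for all $E$ in $M$, and that $\dim M$ is odd. Then the graph of the involution $\tau:E\mapsto E\otimes\omega_X$ equals the diagonal in $\CH^*(M\times M)$. In particular, $\tau$ acts trivially on $\CH^*(M)$ and on $H^*(M)$.
\end{Cor}

\begin{proof}
By Serre duality and stability, $\Ext^2(E,E)=0$ for all $E$ in $M$. So $M$ is smooth, and $(M,\cE,\tau)$ is an Enriques family for a universal sheaf $\cE$. The sheaves $(\tau\times\id)^*\cE$ and $\cE\otimes\omega_X$ differ by a line bundle on $M$, and $\ch(\omega_X)=1$ in $\CH^*(X)$. By Grothendieck--Riemann--Roch and (\ref{twist}), the class $c_m(-W)$ is invariant under $\id\times\tau$. But it equals $[\Delta]-[\Gamma]$, and $\id\times\tau$ exchanges $\Delta$ and $\Gamma$. Hence it is zero.
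\end{proof}

\appendix
\section{A computation on a blow-up}\label{App}

We prove Lemma~\ref{Lm_Chern}. The idea of blowing up the jump locus to extract a vector bundle is taken from \cite{Ma}.

Let $\pi:\wt Z\to Z$ be the blow-up of $Z_0\sqcup Z_2$, with exceptional divisors $j_i:D_i\hookrightarrow\wt Z$, $i=0,2$. Each $D_i$ is a $\PP^{m-1}$-bundle over $Z_i$. Let $\zeta=-D_i|_{D_i}$ be its relative hyperplane class.

\smallskip
\noindent\textbf{Step 1.} We describe the cohomology sheaves $\cH^i$ of the derived pull-back $\pi^*W$.

Over a neighbourhood of a point of $Z_0$, the differential factors as $\cO\to\cO(D_0)\to\cO^m$, where the second arrow is the inclusion of a subbundle. So only $\cH^1$ is nonzero there. Its torsion subsheaf is $\cO_{D_0}(D_0)$, and the quotient is locally free of rank $m-1$.

Over a neighbourhood of a point of $Z_2$, the differential maps $\cO^m$ onto $\cO(-D_2)\subset\cO$. So $\cH^1$ is locally free of rank $m-1$ there, and $\cH^2\cong\cO_{D_2}$.

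It follows that $U=\cH^1/\text{torsion}$ is a vector bundle of rank $m-1$ on $\wt Z$. The torsion of $\cH^1$ is $j_{0*}L_0$, and $\cH^2=j_{2*}L_2$, for line bundles $L_i$ on $D_i$. Their degrees on the fibres of $D_i\to Z_i$ are $-1$ and $0$, so
$$
c_1(L_0)=a_0-\zeta,\qquad c_1(L_2)=a_2,
$$
with $a_i$ pulled back from $Z_i$. In the Grothendieck group of $\wt Z$ we have
\begin{equation}\label{K}
[U]=-\pi^*[W]-[j_{0*}L_0]+[j_{2*}L_2].
\end{equation}

\smallskip
\noindent\textbf{Step 2.} Let $j:D\hookrightarrow\wt Z$ be a smooth divisor with normal class $-\zeta$, and let $L$ be a line bundle on $D$. Riemann--Roch without denominators (\cite{Fu}, Theorem~15.3) gives
$$
c(j_*L)=1+j_*\frac1{1+c_1(L)+\zeta},\qquad c(-j_*L)=1-j_*\frac1{1+c_1(L)}.
$$
Since $D_0$ and $D_2$ are disjoint, (\ref{K}) yields
$$
c(U)=\pi^*c(-W)\cdot\Big(1-j_{0*}\frac1{1+a_0-\zeta}+j_{2*}\frac1{1+a_2+\zeta}\Big).
$$
Take the part of codimension $m$ and apply $\pi_*$. On the left we get 0, because $U$ has rank $m-1$. On the right, apart from $\pi^*c_m(-W)$, every term has the form $j_{i*}(\zeta^k\alpha)$, with $\alpha$ pulled back from $\CH^{m-1-k}(Z_i)$. Its push-forward vanishes for $k<m-1$, while $\pi_*j_{i*}\zeta^{m-1}=[Z_i]$. Therefore
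$$
0=c_m(-W)-[Z_0]+(-1)^{m-1}[Z_2],
$$
which is the assertion of Lemma~\ref{Lm_Chern}. \qed

\end{document}
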